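\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ga}{\alpha}
\newcommand{\gd}{\delta}
\newcommand{\gw}{\omega}
\newcommand{\gs}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cantor}{2^\gw}
\newcommand{\baire}{\gw^\gw}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Hausdorff measures and games\footnote{2020 AMS subject classification 28A78, 28A12, 03E15, 03E60.}}
\author{Claude}
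\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hausdorff measures have a stability property, in every metric space and for every
continuous gauge. It yields the increasing sets lemma with no side conditions. Combined with a game,
it shows that in complete separable metric spaces all analytic sets, and under AD all sets, can be
approximated from inside by compact sets. We determine exactly which discontinuous gauges allow
such an approximation.
\end{abstract}

\section{Introduction}

A \emph{gauge} is a nondecreasing right continuous function $h:[0,\infty)\to[0,\infty)$ which vanishes
at $0$ and nowhere else. For a subset $A$ of a metric space $X$ and $0<\gd\leq\infty$ let
$$\cH^h_\gd(A)=\inf\Big\{\sum_{i\in\gw}h(\diam U^i):A\subset\bigcup_iU^i,\ \diam U^i\leq\gd\Big\},$$
where $\diam\emptyset=0$ and $h(\infty)=\sup h$. The Hausdorff measure is $\cH^h=\sup_\gd\cH^h_\gd$.
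Since the work of Besicovitch \cite{besicovitch} and Davies \cite{davies:analytic} in 1952, the study
of sets of infinite Hausdorff measure has rested on two statements:

\begin{enumerate}
\item (the increasing sets lemma) $\cH^h_\gd(\bigcup_nA_n)=\sup_n\cH^h_\gd(A_n)$ for all sets
$A_0\subset A_1\subset\dots$
\item (inner regularity) the measure of an analytic set is the supremum of the measures of its compact subsets.
\end{enumerate}

\noindent Both are known for continuous gauges under additional assumptions on the space or on the gauge;
see \cite{sion}, \cite{davies:increasing} and \cite[Chapter 2]{rogers}. Whether these assumptions can be dropped has,
to our knowledge, remained unsettled since 1970. A typical case which they do not cover is the gauge $e^{-1/t}$
on the Hilbert space. We show that they can be dropped.

The game which we use for inner regularity comes from Zapletal's work on capacities \cite{z:potential}. There, one player builds a small
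set, and his opponent builds a point and may postpone each move as long as he wishes. If the capacity is
\emph{stable}, then a point outside the set which results from postponing forever can be kept outside
by postponing long enough, apart from a negligible set of points. The following property of Hausdorff measures plays a similar role,
and we give it the same name.

\begin{definition}
\label{stabledefinition}
A \emph{cover} is a sequence $u=\langle U^i,r^i:i\in\gw\rangle$ where $U^i\subset X$, $\diam U^i\leq r^i\leq\infty$ and
$r^0\geq r^1\geq\dots$ Write $|u|=\bigcup_iU^i$ and $w(u)=\sum_ih(r^i)$.

Let $\cF$ be a proper filter on $\gw$ containing the cofinite sets. Covers $u_k=\langle U^i_k,r^i_k:i\in\gw\rangle$
\emph{converge} along $\cF$ if the limits
$$r^i=\lim_{k\to\cF}r^i_k\in[0,\infty),\qquad g^i(x)=\lim_{k\to\cF}\dist(x,U^i_k)\in[0,\infty]$$
exist for all $i\in\gw$ and $x\in X$. Their \emph{limit} is the cover $u=\langle\{g^i=0\},r^i:i\in\gw\rangle$,
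and their \emph{residue} is the set $(\liminf_k|u_k|)\setminus|u|$.

The measure $\cH^h$ is \emph{stable} on $X$ if for every convergent sequence of covers with $w(u_k)\leq\ga<\infty$,
the residue has measure at most $\ga-w(u)$.
\end{definition}

Here $\liminf_kA_k$ is the set of points which belong to all but finitely many of the sets $A_k$. Thus stability
says that the weight lost in the limit pays for the points lost in the limit.

\begin{theorem}
\label{firsttheorem}
Let $h$ be a continuous gauge and let $X$ be any metric space. Then

\begin{enumerate}
\item the measure $\cH^h$ is stable on $X$
\item $\cH^h_\gd(\bigcup_nA_n)=\sup_n\cH^h_\gd(A_n)$ for every increasing sequence of subsets of $X$
and every $0<\gd\leq\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{secondtheorem}
Let $h$ be a continuous gauge, let $X$ be a complete separable metric space, and let $0<\gd\leq\infty$. Then

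\begin{enumerate}
\item every analytic set $A\subset X$ satisfies
$$\cH^h_\gd(A)=\sup\{\cH^h_\gd(K):K\subset A\text{ is compact}\},$$
and the same holds with $\cH^h$ in place of $\cH^h_\gd$
\item (ZF+DC+AD) both equalities hold for every set $A\subset X$.
\end{enumerate}
\end{theorem}

The closest earlier results are the following.

\begin{itemize}
\item Sion and Sjerve \cite{sion} treated all continuous gauges in compact spaces. The device of passing to a limit of covers
and estimating the remainder belongs to this classical line of work.
\item Davies \cite{davies:increasing} proved the increasing sets lemma in general metric spaces under side conditions,
the best known being the doubling condition $h(2t)\leq Ch(t)$.
\item Howroyd \cite{howroyd} found compact subsets of \emph{finite} positive measure in analytic sets of positive measure,
provided that $h$ is doubling, or the space is ultrametric, or it has finite structural dimension. Finiteness
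cannot be achieved in general, by an example of Davies and Rogers \cite{daviesrogers}. Goto \cite{goto} recently
showed that the cardinal invariants of their measure can also differ from those of the doubling case.
\item Under determinacy hypotheses, Zapletal \cite{z:potential} found Borel subsets of non-$\gs$-finite $s$-dimensional
measure in compact spaces. Crone, Fishman and Jackson \cite{crone} and Peng, Wu and Yu \cite{peng} proved inner regularity
for Hausdorff dimension in Euclidean spaces.
\end{itemize}

The difficulty is that in a noncompact space the sets $U^i_k$ approach their limit only pointwise. For a doubling gauge one can
compensate by enlarging the small members of a cover by a fixed factor. For a general gauge the cost of this is out of control.
We show instead that the residue is always a countable union of totally bounded sets and a null set.

The increasing sets lemma in the above form fails for every discontinuous gauge (Example~\ref{jumpexample}).
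Inner regularity tolerates some discontinuities, and there is an exact dividing line. Write $h(t-)$ for the limit from the left.

\begin{theorem}
\label{thirdtheorem}
The following are equivalent for every gauge $h$:

\begin{enumerate}
\item $\limsup_{t\to0}h(t)/h(t-)<\infty$
\item in every complete separable metric space, the $\cH^h$-measure of every analytic set is the supremum of the measures of its
compact subsets
\item every complete separable ultrametric space of positive $\cH^h$-measure has a compact subset of positive measure.
\end{enumerate}

\noindent In ZF+DC+AD, the word ``analytic'' can be omitted from (2).
\end{theorem}

Theorem~\ref{secondtheorem} reduces the search for subsets of finite positive measure to compact spaces. We do not know how far
Howroyd's theorem is from optimal there.

\begin{question}
For which continuous gauges does every compact metric space of positive measure have a subset of finite positive measure?
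\end{question}

For a finite set $F$ we write $B(F,t)$ for the union of the closed balls of radius $t$ with centers in $F$. The distance
to the empty set is $\infty$. We use the basic facts from \cite{rogers} without comment: $\cH^h_\gd$ is countably subadditive, and
$\cH^h$ is a Borel regular outer measure, hence continuous in increasing unions of arbitrary sets. AD is the Axiom of Determinacy
and DC is the Axiom of Dependent Choices. For separable spaces, all our arguments work in ZF+DC.

\section{Stable measures}

In this section $X$ is any metric space and $h$ is a continuous gauge, which we drop from the notation.
We first treat unions of balls which are large compared with the sets allowed in the covers.

\begin{lemma}
\label{balllemma}
Let $\gamma>0$ and $\ga<\infty$. Suppose that $Y\subset X$ is a countable union of sets of diameter $\leq\gamma$, and
$\cH_\gamma(Y\cap B(F,2\gamma))\leq\ga$ for every finite set $F\subset Y$. Then $\cH_\gamma(Y)\leq\ga$.
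\end{lemma}

\begin{proof}
We may assume that $Y$ is the whole space. Let $\beta\leq\ga$ be the supremum of the numbers $\cH_\gamma(B(F,\gamma))$ over all finite
sets $F$. Fix $\eps>0$ and choose finite sets $F_0\subset F_1\subset\dots$ such that
$$Y=\bigcup_sB(F_s,\gamma),\qquad\cH_\gamma(B(F_s,\gamma))>\beta-\eps2^{-s}.$$
Let $W_s=B(F_{s+1},2\gamma)\setminus B(F_s,2\gamma)$. We will show that $\cH_\gamma(W_s)\leq\eps2^{-s}$. This is enough, since
$Y=B(F_0,2\gamma)\cup\bigcup_sW_s$ then gives $\cH_\gamma(Y)\leq\ga+2\eps$.

Let $\eta>0$. Since $\cH_\gamma(W_s)$ is finite, we can write $W_s=W'\cup W''$, where $W'$ is a finite union of sets of diameter
$\leq\gamma$ and $\cH_\gamma(W'')<\eta$. Choose a finite set $F'$ with $W'\subset B(F',\gamma)$. The set $W'$ is disjoint from
$B(F_s,2\gamma)$, so no set of diameter $\leq\gamma$ meets both $W'$ and $B(F_s,\gamma)$. Therefore
$$\cH_\gamma(W')+\cH_\gamma(B(F_s,\gamma))\leq\cH_\gamma(B(F'\cup F_s,\gamma))\leq\beta.$$
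It follows that $\cH_\gamma(W_s)<\eps2^{-s}+\eta$, and $\eta$ was arbitrary.
\end{proof}

\begin{lemma}
\label{stablelemma}
The measure $\cH$ is stable on $X$.
\end{lemma}

\begin{proof}
Use the notation of Definition~\ref{stabledefinition}. Let $R$ be the residue and let $\lambda=\ga-w(u)$. The phrase
``for most $k$'' refers to the filter $\cF$. Passing to the limit in the triangle inequality gives
$$d(x,y)\leq g^i(x)+g^i(y)+r^i.$$
Thus the set $\{g^i\leq\eps\}$ has diameter at most $r^i+2\eps$ for all $\eps\geq0$; in particular $u$ is indeed a cover.
The continuity of $h$ gives $w(u)\leq\ga$, and so $r^i\to0$ as $i\to\infty$.

We begin by making the distances to the sets $U^i_k$ uniformly positive. Choose numbers $0<\eps_i\leq2^{-i}$ with
$h(r^i+2\eps_i)\leq h(r^i)+2^{-i}$. Let $N$ be the set of all $x$ such that $g^i(x)\leq\eps_i$ for infinitely many $i$.
For every $m$ it is covered by the sets $\{g^i\leq\eps_i\}$ for $i\geq m$, and so $\cH(N)=0$. For $p\geq1$ let
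$$R_p=\Big\{x\in\bigcap_{k\geq p}|u_k|:g^i(x)>\eps_i/p\text{ for all }i\in\gw\Big\}.$$
These sets increase with $p$. They cover $R\setminus N$, since all the functions $g^i$ are positive on $R$. So it is enough
to fix $p$ and prove that $\cH(R_p)\leq\lambda$.

\begin{claim}
\label{boundedclaim}
If $Y\subset R_p$ is totally bounded then $\cH(Y)\leq\lambda$.
\end{claim}

\begin{proof}
Let $\gamma>0$ and take any $m\geq1$ with $r^m<\gamma$. Let $\eta=\min_{i<m}\eps_i/p$ and choose a finite set $F\subset Y$ with
$Y\subset B(F,\eta)$. For most $k$ we have $k\geq p$, $r^m_k<\gamma$, and $\dist(y,U^i_k)>\eta$ for all $y\in F$ and $i<m$.
For such $k$ the set $Y$ is covered by the sets $U^i_k$ with $i\geq m$, and so
$$\cH_\gamma(Y)\leq\ga-\sum_{i<m}h(r^i_k).$$
Take the limit along $\cF$, then let $m\to\infty$, and finally let $\gamma\to0$.
\end{proof}

The next claim is the heart of the proof. The large members of the covers eventually avoid any given small ball, and the very small
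members can be handled by Lemma~\ref{balllemma}. There are only finitely many members of intermediate size, and those which
matter stay near a finite set of points.

\begin{claim}
\label{finiteclaim}
$\cH_{6\gamma}(R_p)<\infty$ for every $\gamma>0$.
\end{claim}

\begin{proof}
Choose successively $m$, $\rho$ and $n\geq m$ so that
$$r^m<\gamma,\qquad 0<\rho\leq\gamma,\qquad\rho\leq\eps_i/p\text{ for all }i<m,\qquad r^n<\rho/2.$$
Call an index $i<n$ \emph{near} if there is a point $x_i\in R_p$ with $g^i(x_i)\leq\rho$, and fix one such point for each near index.
By the choice of $\rho$, a near index $i$ satisfies $i\geq m$. So for most $k$ we have $r^i_k<\gamma$ and
$\dist(x_i,U^i_k)<2\gamma$, and therefore $U^i_k\subset B(\{x_i\},3\gamma)$. Let
$$G=\{x_i:i\text{ is near}\},\qquad Y=R_p\setminus B(G,3\gamma).$$

Suppose that $F\subset Y$ is finite. For most $k$, all of the following hold:

\begin{itemize}
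\item $k\geq p$ and $r^n_k<\rho/2$
\item $U^i_k\cap Y=\emptyset$ for every near index $i$
\item $U^i_k\cap B(F,\rho)=\emptyset$ for every index $i<n$ which is not near.
\end{itemize}

\noindent The last item holds because for such an index, $g^i>\rho$ at each of the finitely many points of $F$.
Hence $Y\cap B(F,\rho)$ is covered by the sets $U^i_k$ with $i\geq n$, and $\cH_{\rho/2}(Y\cap B(F,\rho))\leq\ga$.
Taking $F$ to be a singleton, we also see that $Y$ is covered by those of the countably many sets $U^i_k$ which have
diameter $\leq\rho/2$.

Lemma~\ref{balllemma} now gives $\cH_{\rho/2}(Y)\leq\ga$. The set $B(G,3\gamma)$ is a union of at most $n$ sets of
diameter $\leq6\gamma$, and so $\cH_{6\gamma}(R_p)\leq\ga+nh(6\gamma)$.
\end{proof}

By Claim~\ref{finiteclaim}, for every $n\geq1$ we have $R_p\subset P_n\cup Q_n$, where $P_n$ is a finite union of sets of diameter
$\leq1/n$ and $\cH_{1/n}(Q_n)<2^{-n}$. The points which belong to infinitely many of the sets $Q_n$ form an $\cH$-null set.
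Every other point of $R_p$ belongs to one of the sets $Y_m=R_p\cap\bigcap_{n\geq m}P_n$. These sets are totally bounded and
they increase with $m$. By Claim~\ref{boundedclaim}, $\cH(R_p)\leq\sup_m\cH(Y_m)\leq\lambda$.
\end{proof}

Convergent sequences of covers are easy to come by. Suppose that the numbers $r^0_k$ are bounded. Then the covers $u_k$ converge
along every nonprincipal ultrafilter. If $X$ is separable, then a subsequence converges along the cofinite filter: the functions
$\dist(\cdot,U^i_k)$ are $1$-Lipschitz or identically $\infty$, so it is enough to arrange convergence on a countable dense set,
by diagonalization.

\begin{corollary}
\label{fatoucorollary}
If $\gd_k\to\gd$ in $(0,\infty]$ and $A_k\subset X$ are arbitrary sets, then
$$\cH_\gd(\liminf_kA_k)\leq\liminf_k\cH_{\gd_k}(A_k).$$
\end{corollary}

\begin{proof}
Let $\ga$ be a real number larger than the right hand side. Passing to a subsequence only enlarges the set $\liminf_kA_k$, so we may
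assume that $\cH_{\gd_k}(A_k)<\ga$ for all $k$. There are covers $u_k$ with $A_k\subset|u_k|$, $r^0_k\leq\gd_k$ and $w(u_k)\leq\ga$.
Indeed, take a family of sets witnessing $\cH_{\gd_k}(A_k)<\ga$. Assign to each set its diameter, or a sufficiently small positive number
if the diameter is zero. These positive numbers tend to zero, so they can be listed in nonincreasing order.

If the numbers $r^0_k$ are unbounded, then $\gd=\infty$ and $h(\infty)\leq\ga$, so that $\cH_\gd(X)\leq\ga$. Otherwise we may
assume that the covers converge, with limit $u$ and residue $R$. Since $r^0\leq\gd$, Lemma~\ref{stablelemma} gives
$$\cH_\gd(\liminf_kA_k)\leq\cH_\gd(|u|)+\cH(R)\leq w(u)+(\ga-w(u))=\ga.\qedhere$$
\end{proof}

Theorem~\ref{firsttheorem} is now proved: item (1) is Lemma~\ref{stablelemma}, and item (2) is the case of an increasing sequence
and $\gd_k=\gd$ in the corollary.

\section{The covering game}

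Let $h$ be a continuous gauge again, and let $X$ be a nonempty complete separable metric space.
Fix real numbers $0<\gd<\gd'$ and $\ga>0$.

We adapt the integer game of \cite[Section 2]{z:potential}. In the treatment of Hausdorff measures in that paper the space is compact,
and Player I lists basic open sets. In general, no countable family of open sets approximates all sets from outside in diameter.
We let Player I describe his sets by Lipschitz functions instead. These form a compact space, so he needs only two options at each move,
and a strategy of his opponent then has compact range. Restricting one player to finitely many options is a known way to
inscribe compact sets; see \cite{rojas} for the case of $\gs$-porosity.

\begin{definition}
A \emph{code} is a sequence $c=\langle f^i,r^i:i\in\gw\rangle$ such that

\begin{enumerate}
\item $\gd'\geq r^0\geq r^1\geq\dots\geq0$, and the weight $w(c)=\sum_ih(r^i)$ is at most $\ga$
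\item each $f^i:X\to[-1,1]$ is a $1$-Lipschitz function
\item $\min(1,d(x,y)-r^i)\leq\max(f^i(x),0)+\max(f^i(y),0)$ for all $i\in\gw$ and $x,y\in X$.
\end{enumerate}

\noindent Let $O(c)=\bigcup_i\{f^i<0\}$ and $\tilde O(c)=\bigcup_i\{f^i\leq0\}$.
\end{definition}

Give the set $\cC$ of all codes the topology of pointwise convergence. The three conditions are closed, and a code is determined by
the numbers $r^i$ and the values of the functions $f^i$ on a countable dense set. So $\cC$ is compact and metrizable. The set
$\{\langle c,x\rangle:x\in O(c)\}$ is open in $\cC\times X$. By item (3), the set $\{f^i\leq0\}$ has diameter at most $r^i$,
and therefore $\cH_{\gd'}(\tilde O(c))\leq w(c)$.

\begin{claim}
\label{codeclaim}
\begin{enumerate}
\item If $\cH_\gd(B)<\ga$ then $B\subset O(c)$ for some code $c$.
\item If $c_j\to c$ in $\cC$, then $(\liminf_j\tilde O(c_j))\setminus\tilde O(c)$ is a Borel set of $\cH$-measure at most $\ga-w(c)$.
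\end{enumerate}
\end{claim}

\begin{proof}
For (1), take sets $U^i$ witnessing $\cH_\gd(B)<\ga$. Choose $0<\eps_i\leq1$ so small that the numbers $r^i=\diam U^i+2\eps_i$
satisfy $r^i\leq\gd'$ and $\sum_ih(r^i)\leq\ga$. Let $f^i=\min(1,\dist(\cdot,U^i)-\eps_i)$. If neither $f^i(x)$ nor $f^i(y)$ equals $1$,
then $d(x,y)\leq f^i(x)+f^i(y)+r^i$. This verifies item (3) of the definition. Rearrange the pairs so that the numbers $r^i$ do not increase.

For (2), write $c_j=\langle f^i_j,r^i_j:i\in\gw\rangle$ and consider the covers $u_j=\langle\{f^i_j\leq0\},r^i_j:i\in\gw\rangle$.
Pass to a subsequence which converges along the cofinite filter to a cover $u$; this only enlarges the set in question.
Clearly $w(u)=w(c)$. Since $\dist(x,\{f^i_j\leq0\})\geq f^i_j(x)$, in the limit $g^i\geq f^i$, and so $|u|\subset\tilde O(c)$.
The set in question is thus contained in the residue, and Lemma~\ref{stablelemma} applies.
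\end{proof}

Suppose that $L\subset X$ is a compact set with $\cH_\gd(L)<\ga$. Let $\cC_L$ be the closure of the set $\{c\in\cC:L\subset O(c)\}$.
It is nonempty by Claim~\ref{codeclaim}(1). By Claim~\ref{codeclaim}(2), every code $c\in\cC_L$ satisfies
$\cH(L\setminus\tilde O(c))\leq\ga-w(c)$, and consequently
\begin{equation}
\label{lbound}
\cH_{\gd'}(L\cup\tilde O(c))\leq\ga.
\end{equation}
Fix a continuous surjection $\phi:\cantor\to\cC_L$. Suppose also that $\pi:\baire\to X$ is a continuous map and $P\subset\baire$,
and write $A=\pi[P]$.

The game $G(L)$ has $\gw$ many rounds. In round $k$, Player I plays a bit $z(k)$, and then Player II either passes or plays a
natural number. Player II wins if

\begin{itemize}
\item he plays infinitely many numbers, and they form a sequence $y\in P$
\item $\pi(y)\notin O(\phi(z))$.
\end{itemize}

\noindent This is an integer game. If $P=\baire$ then its payoff set is Borel, and so it is determined by \cite{martin}.

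\begin{lemma}
\label{gamelemma}
\begin{enumerate}
\item If Player II has a winning strategy in $G(L)$, then there is a compact set $K\subset A$ with $\cH_\gd(K\cup L)\geq\ga$.
\item If Player I has a winning strategy in $G(L)$, then there is a set $B\supset L$ with $\cH_{\gd'}(B)\leq\ga$ such that
$A\setminus B$ is covered by countably many Borel sets of finite $\cH$-measure.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $y(z)\in P$ be the sequence with which the strategy answers $z\in\cantor$. Each entry of $y(z)$ depends on only finitely
many bits of $z$. So the map $z\mapsto\pi(y(z))$ is continuous, and its range $K\subset A$ is compact. If $\cH_\gd(K\cup L)<\ga$,
then Claim~\ref{codeclaim}(1) gives a code $c$ with $K\cup L\subset O(c)$. This code belongs to $\cC_L$, and Player I defeats
the strategy by playing any $z$ with $\phi(z)=c$.

For (2), let $\gs$ be the strategy. By a position we mean a finite sequence of complete rounds which is consistent with $\gs$.
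For a position $\tau$, let $z_\tau$ be the sequence of bits which $\gs$ produces if Player II passes in all rounds after $\tau$,
and let $c_\tau=\phi(z_\tau)$. For $n\in\gw$ and $j$ at least the length of $\tau$, let $\tau(j,n)$ be the extension of $\tau$ in which
Player II passes until round $j$, and plays $n$ in round $j$, which is the last one.

The sequences $z_{\tau(j,n)}$ and $z_\tau$ have the same first $j$ bits. So $c_{\tau(j,n)}\to c_\tau$ as $j\to\infty$, and by
Claim~\ref{codeclaim}(2) each of the countably many Borel sets
$$R_{\tau,n}=\big(\liminf_j\tilde O(c_{\tau(j,n)})\big)\setminus\tilde O(c_\tau)$$
has finite measure. Let $B=L\cup\tilde O(c_\emptyset)$. By \eqref{lbound}, $\cH_{\gd'}(B)\leq\ga$. It remains to show that the
sets $R_{\tau,n}$ cover $A\setminus B$.

Suppose that $y\in P$ and the point $x=\pi(y)$ belongs neither to $B$ nor to any of the sets $R_{\tau,n}$. We build positions
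$\tau_i$ with $x\notin\tilde O(c_{\tau_i})$, starting with $\tau_0=\emptyset$. Given $\tau_i$, the point $x$ lies outside both
$\tilde O(c_{\tau_i})$ and $R_{\tau_i,y(i)}$. So there is $j$ such that $x\notin\tilde O(c_{\tau_i(j,y(i))})$, and we let
$\tau_{i+1}=\tau_i(j,y(i))$.

The union of these positions is a play consistent with $\gs$ in which Player II produces $y$. If $z$ is the sequence of bits in this play,
then $z_{\tau_i}\to z$ and $c_{\tau_i}\to\phi(z)$. The set $\{c:x\in O(c)\}$ is open and contains none of the codes $c_{\tau_i}$.
Hence $x\notin O(\phi(z))$ and Player II has won, a contradiction.
\end{proof}

The sets of finite measure in the lemma are handled by the classical measurability theorems. The following is
\cite[17.11 and 21.10]{kechris} for analytic sets, and it comes from \cite{mycielski} under AD.

\begin{fact}
\label{measurefact}
Let $\mu$ be a finite Borel measure on a Polish space and let $A$ be an analytic set, or an arbitrary set if ZF+DC+AD is assumed.
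Then $A$ is the union of a $\gs$-compact set and a subset of a $\mu$-null Borel set.
\end{fact}

\begin{corollary}
\label{compactcorollary}
Let $A\subset X$ be an analytic set, or an arbitrary set if ZF+DC+AD is assumed. If $\cH_\gd(K)<\ga$ for all compact sets $K\subset A$,
then $\cH_{\gd'}(A)\leq\ga$.
\end{corollary}

\begin{proof}
We may assume that $A\neq\emptyset$. In the analytic case, let $P=\baire$ and let $\pi$ be a continuous map onto $A$.
Under AD, let $\pi$ be a continuous map onto $X$ and let $P=\pi^{-1}A$. In both cases the game $G(L)$ is determined for every compact
set $L\subset A$. By Lemma~\ref{gamelemma}(1) and the assumption on $A$, the winner is Player I.

By induction on $n$ we choose compact sets $L_n\subset A$ and $K_{n,j}\subset A$ for $j\in\gw$, sets $B_n$, and $\cH$-null sets $N_n$
such that

\begin{itemize}
\item $L_n=\bigcup_{m,j<n}K_{m,j}$
\item $L_n\subset B_n$ and $\cH_{\gd'}(B_n)\leq\ga$
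\item $A\setminus B_n\subset N_n\cup\bigcup_jK_{n,j}$.
\end{itemize}

\noindent The set $B_n$ is given by Lemma~\ref{gamelemma}(2) for the game $G(L_n)$. For the last item, apply Fact~\ref{measurefact} to
the restrictions of $\cH$ to the countably many Borel sets of finite measure which cover $A\setminus B_n$.

Let $x\in A\setminus\bigcup_nN_n$. If $x$ belongs to some set $K_{m,j}$, then $x\in L_n\subset B_n$ for all large $n$. If it does not,
then $x\in B_n$ for all $n$. So $A$ is contained in $\liminf_nB_n$ up to a null set, and Corollary~\ref{fatoucorollary} gives
$\cH_{\gd'}(A)\leq\ga$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{secondtheorem}]
Suppose first that $\gd<\infty$, and let $\ga$ be a real number larger than the supremum of $\cH_\gd(K)$ over the compact sets $K\subset A$.
By Corollary~\ref{compactcorollary}, $\cH_{\gd+1/k}(A)\leq\ga$ for all $k\geq1$. By Corollary~\ref{fatoucorollary}, $\cH_\gd(A)\leq\ga$.
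This proves the equality for $\cH_\gd$, and the equality for $\cH$ follows by taking the supremum over $\gd$.

If $\gd=\infty$, then Theorem~\ref{firsttheorem}(2) reduces the problem to the intersections of $A$ with balls. On the subsets of a ball,
$\cH_\infty$ agrees with $\cH_\gd$ for every sufficiently large finite $\gd$.
\end{proof}

\section{Gauges with jumps}

We turn to Theorem~\ref{thirdtheorem}. The implication from (2) to (3) is trivial, and the implication from (3) to (1) is
Example~\ref{treeexample} below. Here we derive (2) from (1).

\begin{lemma}
\label{smoothlemma}
Suppose that $h$ is a gauge, $C\geq1$, $t_0>0$, and $h(t)\leq Ch(t-)$ for all $0<t\leq t_0$. Then there is a continuous gauge $g$ with
$h/(2C)\leq g\leq2Ch$ on the interval $[0,t_0]$.
\end{lemma}

\begin{proof}
Let $t_{n+1}=\inf\{t:h(t)\geq h(t_n)/(2C)\}$. This number is positive because $h(t)\to0$ as $t\to0$, and it is smaller than $t_n$
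because $h(t_n-)\geq h(t_n)/C$. Right continuity and the bound on the jumps give
$$\frac{h(t_n)}{2C}\leq h(t_{n+1})\leq Ch(t_{n+1}-)\leq\frac{h(t_n)}{2}.$$
In particular $t_n\to0$. Let $g$ agree with $h$ at $0$ and at the points $t_n$, and let it be linear on each interval $[t_{n+1},t_n]$ and
constant past $t_0$. On $[t_{n+1},t_n]$ both functions take values between $h(t_n)/(2C)$ and $h(t_n)$.
\end{proof}

\begin{corollary}
Item (1) of Theorem~\ref{thirdtheorem} implies item (2). In ZF+DC+AD it implies item (2) for all sets.
\end{corollary}

\begin{proof}
Let $A$ be the set in question. If $\cH^h(A)<\infty$, then $A$ is contained in a Borel set of finite measure, and
Fact~\ref{measurefact} applies to the restriction of $\cH^h$ to this Borel set. Suppose that $\cH^h(A)=\infty$, and take the gauge $g$ from
Lemma~\ref{smoothlemma}. The measures $\cH^g$ and $\cH^h$ differ by a factor of at most $2C$, so $\cH^g(A)=\infty$.
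By Theorem~\ref{secondtheorem}, $A$ has compact subsets of arbitrarily large $\cH^g$-measure, and hence of arbitrarily large $\cH^h$-measure.
\end{proof}

\section{Examples}

Both examples below use sets whose diameter is a point of discontinuity of the gauge and is not attained.

\subsection{A single jump}

\begin{example}
\label{jumpexample}
Suppose that $h(t-)<h(t)$ for some $t>0$. Let $X=\gw\times\R$, and let the distance between distinct points $\langle i,a\rangle$ and
$\langle j,b\rangle$ be $t(1-2^{-1-\max(i,j)})$. This is an ultrametric. Let $\gd\geq t$. The sets $A_n=\{0,\dots,n\}\times\R$ increase to $X$
and have diameter $<t$, so $\cH^h_\gd(A_n)\leq h(t-)$.

On the other hand, consider a countable family of sets $U^i$ covering $X$ with $\sum_ih(\diam U^i)<\infty$. Only finitely many of them have more
than one point, since all nonzero distances are at least $t/2$. These finitely many sets cover all but countably many points.
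So one of them meets infinitely many of the sets $\{j\}\times\R$ and has diameter $t$. Thus $\cH^h_\gd(X)\geq h(t)$, and the increasing
sets lemma fails.
\end{example}

\subsection{Unbounded jumps}

\begin{example}
\label{treeexample}
Suppose that $\limsup_{t\to0}h(t)/h(t-)=\infty$. We construct a complete separable ultrametric space of infinite $\cH^h$-measure in which
all compact sets are null.
\end{example}

Choose positive numbers $t_n$ for $n\in\gw$ so that
$$t_{n+1}<t_n/2,\qquad h(t_n)\leq1,\qquad h(t_n-)\leq2^{-n}h(t_n).$$
Take pairwise disjoint finite sets $T_n$ such that $T_0$ is a singleton and, for $n\geq1$, the size of $T_n$ is the least integer
$\geq1/h(t_n)$. For $n\geq1$ we then have
\begin{equation}
\label{sizes}
|T_n|h(t_n)\geq1,\qquad|T_n|h(t_n-)\leq2^{1-n}.
\end{equation}
Write $n(s)=n$ for $s\in T_n$. We turn $T=\bigcup_nT_n$ into a tree whose root is the element of $T_0$. For every $n\geq1$, pick one node
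in $\bigcup_{m<n}T_m$ and declare all elements of $T_n$ to be its children. Do this in such a way that every node is picked infinitely
many times. By \eqref{sizes}, for every node $s$,
\begin{equation}
\label{children}
\sum\{h(t_{n(v)}):v\text{ is a child of }s\}=\infty.
\end{equation}

Let $X$ be the set of infinite branches of $T$, and let $[s]$ be the set of branches through $s$. Suppose that distinct branches $x,y$ have
last common node $s$, and that they continue through its children $v,v'$. Put
$$d(x,y)=t_{n(s)}\big(1-2^{-\max(n(v),n(v'))}\big).$$
This number lies in the interval $[t_{n(s)}/2,t_{n(s)})$, while all distances within a set $[v]$, for a child $v$ of $s$, are smaller than
$t_{n(s)}/2$. It follows that $d$ is an ultrametric, and the countably many sets $[s]$ form a clopen basis for its topology. In a Cauchy sequence
of branches, the node at each level is eventually constant. So the space is complete.

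\begin{claim}
Every compact set $K\subset X$ is $\cH^h$-null.
\end{claim}

\begin{proof}
For each node $s$, the set $K$ meets $[v]$ for only finitely many children $v$ of $s$. Therefore $\diam(K\cap[s])<t_{n(s)}$.
For every $m\geq1$ the sets $K\cap[s]$ with $n(s)\geq m$ cover $K$, and \eqref{sizes} gives
$\cH^h_{t_m}(K)\leq\sum_{n\geq m}2^{1-n}$.
\end{proof}

\begin{claim}
$\cH^h(X)=\infty$.
\end{claim}

\begin{proof}
Let $U^i\subset X$ for $i\in\gw$ be sets of diameter $<t_0$ with $\sum_ih(\diam U^i)<\infty$. We will find a branch outside their union.
If $U^i$ has more than one point, let $s_i$ be the last node common to all of its elements. Then
$t_{n(s_i)}/2\leq\diam U^i\leq t_{n(s_i)}$. So each node is equal to $s_i$ for only finitely many $i$. Moreover, if
$\diam U^i<t_{n(s_i)}$, then $U^i$ meets $[v]$ for only finitely many children $v$ of $s_i$.

Call a node $s$ \emph{full} if $s=s_i$ and $\diam U^i=t_{n(s)}$ for some $i$. The root is not full. The sum of $h(t_{n(s)})$ over the
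full nodes is finite, so by \eqref{children} every node has infinitely many children which are not full. Consequently, a node $s$ which is not full
has infinitely many children $v$ such that $v$ is not full and $[v]$ is disjoint from all the sets $U^i$ with $s_i=s$.

Build a branch $x$ by starting at the root and always moving to such a child. At step $k$, if $U^k$ is a singleton, choose the child $v$ so
that also $[v]\cap U^k=\emptyset$. Then $x$ is in none of the singletons. If $x$ belonged to a set $U^i$ with more than one point, then $s_i$
would lie on $x$, and this is excluded by the choice of the next node of $x$.
\end{proof}

This completes the example and the proof of Theorem~\ref{thirdtheorem}.

\end{document}
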